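\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\newcommand{\Sn}{\mathbb S_n}
\newcommand{\Gn}{\mathbb G_n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\m}{\mathfrak m}
\newcommand{\be}{\mathbf e}
\newcommand{\br}{\mathbf r}
\newcommand{\Otop}{\mathcal O^{\mathrm{top}}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Sp}{\mathcal Sp}
\newcommand{\LK}{L_{K(n)}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{tr}
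\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Connective models for all higher real $K$-theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite subgroup of the Morava stabilizer group, at any prime $p$ and any height $n$. We show that, for every sufficiently large finite field $k$, the higher real $K$-theory $EO_n(G)=E(k,\Gamma)^{hG}$ is the $K(n)$-localization of a connective spectrum whose mod $p$ cohomology is finitely presented over the Steenrod algebra. We also construct a connective $E_\infty$-ring with the same finiteness property, from which $EO_n(G)$ is obtained by inverting one element and $K(n)$-localizing.

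The $E_\infty$-ring comes from a compact unitary Shimura variety over a CM field, on which $G$ acts with a fixed point of height $n$. We remove the contributions of the remaining points of height $n$ by lifting a relation in the Burnside ring of $G$ to a map of spectra, built from Hecke correspondences.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Real $K$-theory and topological modular forms have connective versions, $\mathrm{ko}$ and $\mathrm{tmf}$, whose cohomology is finitely presented over the Steenrod algebra. We construct connective spectra with this property for the higher real $K$-theories attached to all primes, heights and finite groups. The construction spreads out the action of a finite group on Lubin--Tate space to an action on a projective variety.

\subsection{Motivation}
Let $\Gamma$ be the Honda formal group of height $n$ at the prime $p$, and let $E(k,\Gamma)$ be its Lubin--Tate theory over a finite field $k\supset\F_{p^n}$. The Morava stabilizer group $\Sn$ acts on $E(k,\Gamma)$ through $E_\infty$-maps \cite{GH}. Devinatz and Hopkins \cite{DH} identify the $K(n)$-local sphere with the homotopy fixed points of $\Gn=\Sn\rtimes\Gal(\F_{p^n}/\F_p)$ on $E_n=E(\F_{p^n},\Gamma)$. The Hopkins--Miller higher real $K$-theories
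\[EO_n(G)=E(k,\Gamma)^{hG},\qquad G\subset\Sn\text{ finite},\]
are the standard approximations to this spectrum.

\subsubsection*{Connective models}
The Adams spectral sequence does not see $EO_n(G)$, since its mod $p$ homology is zero. Truncating is not enough: for $n>1$, the group $\pi_0EO_n(G)$ is not finitely generated over $\Z_p$. Carrick, Hill and Ravenel \cite[Section 1.1]{CHR} therefore single out the problem of finding connective models with good finiteness properties.

The relevant notion is due to Mahowald and Rezk \cite{MR}. A bounded below $p$-complete spectrum is an \emph{fp spectrum} if its cohomology is finitely presented over the Steenrod algebra. Equivalently, its homology is
\begin{equation}\label{eq:fp}
\cA_*\square_{\cA(m)_*}M
\end{equation}
for some $m$ and some finite comodule $M$, so that its Adams $E_2$-page is $\Ext_{\cA(m)_*}(\F_p,M)$. In the formulation of Carrick and Hill \cite[Section 2.1]{CH}, one asks for an fp spectrum $eo_n(G)$ with
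\[\LK eo_n(G)\simeq EO_n(G).\]

\subsubsection*{Real bordism}
For cyclic $2$-groups, models come from the quotients $BP^{((G))}\langle m\rangle$ of norms of Real bordism, which go back to Hill--Hopkins--Ravenel \cite{HHR}. Beaudry--Hill--Shi--Zeng \cite{BHSZ} related them to Lubin--Tate theory by inverting one element and $K(n)$-localizing; see also \cite{QZ}. Carrick and Hill \cite{CH} proved that their fixed points are fp spectra. The comodule $M$ is studied in \cite{CHR} for $G=C_2$, and in \cite{Car} for $G=C_4$ at height $2$.

This method is special to cyclic $2$-groups. Already at $p=2$, the maximal finite $2$-subgroups of $\Sn$ are quaternion groups when $n\equiv2\bmod4$ \cite{Hew}, and Carrick and Hill ask for an analogue of their models in that case \cite[Section 2, Question (2)]{CH}.

\subsubsection*{Automorphic forms}
The other source of models is algebraic geometry, as for $\mathrm{tmf}$. Behrens and Lawson \cite{BL} attached $E_\infty$-rings $\mathrm{TAF}$ to unitary groups over $\Q$ of signature $(1,n-1)$. The $K(n)$-localization of $\mathrm{TAF}$ is a product of higher real $K$-theories, indexed by the height $n$ points of a Shimura stack.

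There are two obstacles to extracting a model of $EO_n(G)$. First, $G$ need not occur. Behrens and Hopkins \cite[Theorem 1.3]{BH} showed that, for odd $p$, a maximal finite subgroup of $\Sn$ containing $p$-torsion is the automorphism group of such a point only if $p\le7$ and $n=(p-1)p^{j}$. They also embedded these groups in division algebras over larger CM fields, but the resulting Shimura stacks do not have the signature needed for topology. Second, there are in general many points of height $n$, and their automorphism groups differ. We remove both obstacles.

\subsection{Main results}
In the following statements $p$ is any prime, $n\ge1$, and $G$ is any finite subgroup of $\Sn$. A finite field is \emph{sufficiently large} if it contains a certain finite field depending on $G\subset\Sn$.

\begin{theorem}[Theorem \ref{thm:exact}]\label{mainexact}
For every sufficiently large finite field $k$, there is a connective genuine $G$-spectrum $\be$ with a map $\be\to E(k,\Gamma)$ such that, for every $H\subset G$, the spectrum $eo_n(H):=\be^H$ is an fp spectrum of type $n$ and
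\[\LK eo_n(H)\xrightarrow{\ \simeq\ }E(k,\Gamma)^{hH}.\]
The underlying homotopy groups of $\be$ are torsion free and concentrated in even degrees.
\end{theorem}

If we allow an element to be inverted, as in \cite{BHSZ}, the models may be taken to be commutative rings.

\begin{theorem}[Theorem \ref{thm:ring}]\label{mainring}
For every sufficiently large finite field $k$, there are a connective $E_\infty$-ring $\br$ in genuine $G$-spectra, an $E_\infty$-map $\br\to E(k,\Gamma)$, and a class $\Delta\in\pi_*\br^G$ with the following properties. For every $H\subset G$, the ring $\br^H$ is an fp spectrum of type $n$, the ring $E(k,\Gamma)^{hH}$ is a direct factor of $\LK\br^H$, and
\[\LK\big(\br^H[\Delta^{-1}]\big)\xrightarrow{\ \simeq\ }E(k,\Gamma)^{hH}.\]
\end{theorem}

In particular, the unit of $EO_n(G)$ factors through a connective $E_\infty$-ring with homology of the form \eqref{eq:fp}. We also obtain a statement for the extended stabilizer group.

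\begin{corollary}[Corollary \ref{cor:extended}]
For every finite subgroup $G'\subset\Gn$, a nonempty finite sum of copies of $E_n^{hG'}$ is the $K(n)$-localization of a connective fp spectrum of type $n$.
\end{corollary}

These are existence theorems. Enlarging $k$ replaces $EO_n(G)$ by a finite sum of copies of itself, and we do not prove that one may take $k=\F_{p^n}$. We do not give $\be$ a ring structure, and we do not compute the comodules $M$.

\subsubsection*{Section 2}
Lurie's theorem attaches an $E_\infty$-ring to a projective family of $p$-divisible groups that is everywhere a universal deformation. We show that the connective covers of its homotopy fixed points are fp spectra when stabilizers act faithfully on formal groups. We then show that two height $n$ points joined by an equivariant \'etale correspondence can be cancelled against each other (Theorem \ref{thm:cancel}).

\subsubsection*{Section 3}
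We embed $G$ in a division algebra $\D$ over a CM field. The group $G$ may force $\D$ to ramify at many places above $p$, and this is the source of the signature problem in \cite{BH}. We move the unwanted Hasse invariants into an auxiliary algebra $B$, and realize $\D$ as the $B$-linear endomorphisms of an abelian variety whose $p$-divisible group is \'etale or multiplicative at those places (Proposition \ref{prop:basepoint}).

\subsubsection*{Section 4}
This abelian variety is a $G$-fixed point on a compact Shimura variety of the kind studied by Harris and Taylor \cite{HT}. We prove an equivariant version of the fact that the height $n$ points form one isogeny class (Proposition \ref{prop:isogeny}). It follows that any two such points fixed by $H\subset G$ are joined, up to a Frobenius twist, by an $H$-equivariant Hecke correspondence.

\subsubsection*{Section 5}
The $G$-set of height $n$ points has a fixed point, so it is a unit in the rational Burnside ring. We combine its inverse with the cancellation theorem to prove Theorem \ref{mainexact}.

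\subsection{Notation and conventions}
\begin{enumerate}
\item $D=\End(\Gamma_{\overline\F_p})\otimes\Q$, so that $\Sn=\cO_D^\times$. The field $k$ is finite and contains $\F_{p^n}$, and $W(k)$ is its ring of Witt vectors.
\item $\Sp^{BG}$ is the category of spectra with $G$-action. Its objects are also regarded as cofree genuine $G$-spectra. The Postnikov cover $\tau_{\ge c}M$ is formed in genuine $G$-spectra, so $(\tau_{\ge c}M)^H=\tau_{\ge c}(M^{hH})$.
\item A bounded below $p$-complete spectrum $M$ is fp if and only if $\bigoplus_i\pi_i(M\otimes J)$ is finite for some nonzero finite $p$-local spectrum $J$ \cite[Proposition 3.2]{MR}. It has \emph{type} $n$ if the least chromatic type of such a $J$ is $n+1$.
\item Groups act on schemes on the right, and hence on functions on the left.
\item For abelian varieties and $p$-divisible groups, $\Hom^0=\Hom\otimes\Q$ and $\End^0=\End\otimes\Q$. A $\Q$-polarization is a positive rational multiple of a polarization. It is \emph{prime to $p$} if it is an isomorphism on $p$-divisible groups.
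\end{enumerate}

\section{Versal families and fp spectra}\label{sec:families}
This section contains the homotopy theory we need. We first reduce the fp condition to two properties of a periodic spectrum with $G$-action. We then verify these properties for spectra coming from geometry, and construct maps between such spectra.

\subsection{Finiteness and nilpotence}
\begin{definition}
A spectrum is \emph{coherent} if it is $p$-complete and $L_n$-local, and each of its homotopy groups is a finitely generated $\Z_p$-module. An object of $\Sp^{BG}$ is \emph{nilpotent} if it lies in the thick subcategory generated by the induced objects $G_+\otimes M$.
\end{definition}

Coherent spectra form a thick subcategory, and nilpotent objects form a thick tensor ideal. If $M$ is nilpotent, then the map from $M$ to the tower $\{\Map(EG^{(s)}_+,M)\}_s$, formed with the skeleta of the bar construction, is an equivalence of pro-objects. Indeed, this holds for induced objects and defines a thick subcategory; see \cite[Section 4]{MNN}. The first two properties below follow from this, and the third is proved by the same thick subcategory argument.
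\begin{enumerate}
\item[(N1)] $M$ is a retract of $\Map(EG^{(s)}_+,M)$ for some $s$.
\item[(N2)] There is an $s$ such that every class on the zero line of the homotopy fixed point spectral sequence that survives to $E_s$ lifts to $\pi_*M^{hG}$.
\item[(N3)] For $H\subset G$, the maps $M_{hH}\to M^{hH}$ and $\LK(M^{hH})\to(\LK M)^{hH}$ are equivalences.
\end{enumerate}

\begin{proposition}\label{prop:fp}
Let $M\in\Sp^{BG}$ be nilpotent, with coherent underlying spectrum. For every $H\subset G$ and $c\in\Z$, the spectrum $\tau_{\ge c}(M^{hH})$ is fp, and its $K(n)$-localization is $(\LK M)^{hH}$. If the latter is nonzero, the type is $n$.
\end{proposition}
\begin{proof}
By (N1), $M'=M^{hH}$ is a retract of a finite limit of copies of $M$, so it is coherent. Let $J$ be finite of type $n+1$. Then $M'\otimes J=0$, and so
\[(\tau_{\ge c}M')\otimes J\simeq\Sigma^{-1}(\tau_{<c}M')\otimes J.\]
This spectrum is bounded above and below. Its homotopy groups are finitely generated torsion $\Z_p$-modules. Hence $\tau_{\ge c}M'$ is fp of type at most $n$.

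Bounded above spectra are $K(n)$-acyclic, so (N3) identifies the $K(n)$-localization. For the same reason, an fp spectrum of type less than $n$ is $K(n)$-acyclic.
\end{proof}

\subsection{Versal families}
Let $\cM$ be the stack of $p$-divisible groups of height $n$ and dimension one, over rings in which $p$ is nilpotent.

\begin{definition}\label{def:versal}
A \emph{versal family} is a proper $p$-adic formal scheme $X$ over $W(k)$, with a $p$-divisible group $\cG$ classified by a formally \'etale map $X\to\cM$, such that
\begin{enumerate}
\item the line bundle $\omega$ of invariant differentials of $\cG$ is ample on the special fiber $X_k$, and
\item the set $X^{[n]}$ of closed points at which $\cG$ is connected consists of $k$-rational points.
\end{enumerate}
A map of versal families is a map over $W(k)$ together with an isomorphism of $p$-divisible groups.
\end{definition}

Maps of versal families are formally \'etale and proper, hence finite \'etale. The completed local ring of $X$ at a closed point is the universal deformation ring of the fiber of $\cG$, so $X$ is smooth of relative dimension $n-1$. The set $X^{[n]}$ is cut out by the ideal $I_n=(p,v_1,\dots,v_{n-1})$. At each of its points this is the maximal ideal, by Lubin--Tate theory. In particular $X^{[n]}$ is finite.

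The following theorem of Lurie was stated in \cite[Theorem 8.1.4]{BL}. Davies \cite{Dav} gives a proof based on \cite{Lur}.

\begin{theorem}[Lurie]\label{thm:lurie}
There is an \'etale sheaf $\Otop$ of $E_\infty$-rings on a site of formal stacks that are formally \'etale over $\cM$. This site contains the open formal subschemes of versal families and their completions at closed points. The value on an affine object is Landweber exact, with $\pi_{2j}=\omega^j$, with $\pi_{2j+1}=0$, and with formal group the identity component $\cG^\circ$. These identifications are natural. On the universal deformation of a formal group, $\Otop$ gives Lubin--Tate theory with its Goerss--Hopkins--Miller action.
\end{theorem}

We write $Y(X)=\Otop(X)$. For $t\in X^{[n]}$, we write $E_t=E(k,\cG_t)$ for the value on the completion at $t$, and $\m_t\subset\pi_0E_t$ for the maximal ideal. For part (2) of the next result, compare \cite[Corollary 14.5.6]{BL}.

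\begin{proposition}\label{prop:Y}
Let $X$ be a versal family.
\begin{enumerate}
\item $Y(X)$ is coherent. For $j\gg0$, we have $\pi_{2j+1}Y(X)=0$, and $\pi_{2j}Y(X)$ is free over $\Z_p$.
\item The map $Y(X)\to\prod_{t\in X^{[n]}}E_t$ is a $K(n)$-localization.
\item For $j\gg0$, the map $\pi_{2j}Y(X)/p\to\prod_t\pi_{2j}E_t/p$ is injective, and the map $\pi_{2j}Y(X)\to\prod_t\pi_{2j}E_t/\m_t$ is surjective.
\end{enumerate}
\end{proposition}
\begin{proof}
A finite affine cover trivializing $\omega$ expresses $Y(X)$ as a finite limit of rings $\cR=\Otop(\Spf R)$. These are $p$-complete and Landweber exact of height at most $n$, hence $L_n$-local. The resulting spectral sequence
\[H^s(X,\omega^j)\Longrightarrow\pi_{2j-s}Y(X)\]
has finitely many rows, and its terms are finitely generated because $X$ is proper. For $s>0$ and $j\gg0$ they vanish, by Serre vanishing on $X_k$ and Nakayama's lemma. Thus in high degrees the odd homotopy vanishes, and $\pi_{2j}Y(X)=H^0(X,\omega^j)$ is free with reduction $H^0(X_k,\omega^j)$. This proves (1).

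For each $\cR$, the map $\cR\to\prod_{t\in\Spf R}E_t$ is $I_n$-adic completion on homotopy groups. Since $R$ is Noetherian, the map becomes an equivalence after coning off $p,v_1,\dots,v_{n-1}$. These elements act nilpotently on the $K(n)$-homology of every $\cR$-module, so the map is a $K(n)$-equivalence. Passing to the finite limit gives (2).

The surjectivity in (3) follows from ampleness. For injectivity, it suffices that every connected component of the smooth scheme $X_k$ meets $X^{[n]}$. A component is projective of dimension $n-1$, and $v_i$ is a section of the ample bundle $\omega^{p^i-1}$ on the zero locus of $v_1,\dots,v_{i-1}$. So $v_1,\dots,v_{n-1}$ have a common zero on it.
\end{proof}

The following criterion uses the Hopkins--Ravenel theorem in the manner of Mathew and Meier \cite{MM}.

\begin{proposition}\label{prop:nilpotent}
Let $G$ act on a versal family $X$. Suppose that the stabilizer of every geometric point $y$ of $X_k$ acts faithfully on $\cG_y^\circ$. Then $Y(X)$ is nilpotent.
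\end{proposition}
\begin{proof}
Since $X_k$ is projective, it has a finite cover by $G$-stable affine open sets. It therefore suffices to treat $\cR=\Otop(\Spf R)$, for $\Spf R$ a $G$-stable affine open set.

Let $G$ act trivially on periodic complex bordism $MUP$, and put $R'=\pi_0(\cR\otimes MUP)$. This ring classifies coordinates on the formal group of $\cR$. We claim that the trace $\tr=\sum_gg\colon R'\to R'^G$ is surjective. If not, its image lies in a maximal ideal of $R'^G$, and so, by integrality, in a maximal ideal $\m$ of $R'$. As $|G|=\tr(1)\in\m$, the field $R'/\m$ has characteristic $p$. An element of $G$ that preserves $\m$ and acts trivially on $R'/\m$ fixes a point $y$ of $X_k$ together with a coordinate on $\cG_y^\circ$. By hypothesis it is the identity. The stabilizer of $\m$ thus acts faithfully on $R'/\m$, and some element of this field has nonzero trace under it. Lift that element to $a\in R'$ lying in all the other conjugates of $\m$. Then $\tr(a)\notin\m$, a contradiction.

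Choose $a$ with $\tr(a)=1$, and put $M=\cR\otimes MUP$. Consider the composite in $\Sp^{BG}$
\[M\to\Map(G_+,M)\simeq G_+\otimes M\to M,\]
where the last map is adjoint to multiplication by $a$. On homotopy groups it is multiplication by $\tr(a)$. Hence $M$ is nilpotent.

The spectra $M'$ for which $\cR\otimes M'$ is nilpotent form a thick tensor ideal. It contains $MUP$, and hence $E_n$. By the Hopkins--Ravenel theorem \cite[Chapter 8]{Rav}, $L_nS^0$ lies in the thick tensor ideal generated by $E_n$, and $\cR\otimes L_nS^0\simeq\cR$. So $\cR$ is nilpotent.
\end{proof}

\subsection{Cancellation along correspondences}
A map $b\colon X'\to X$ of versal families induces equivalences $b_z^*\colon E_{b(z)}\to E_z$ for $z\in X'^{[n]}$. We need a map in the other direction as well.

\begin{lemma}\label{lem:transfer}
If $b\colon X'\to X$ is a $G$-equivariant map of versal families, there is a map $b_!\colon Y(X')\to Y(X)$ in $\Sp^{BG}$ whose effect on $\pi_*\LK$ is
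\[(b_!y)_t=\sum_{b(z)=t}(b_z^*)^{-1}y_z.\]
\end{lemma}
\begin{proof}
After decomposing $X$, we may assume that $b$ has constant degree $d$, and the case $d=0$ is trivial. Let $P\to X$ be the $\Sigma_d$-torsor of orderings of the fibers of $b$. It is a versal family with commuting actions of $G$ and $\Sigma_d$, and it has evaluation maps $\mathrm{ev}_i\colon P\to X'$. By \'etale descent,
\[Y(X')=Y(P)^{h\Sigma_{d-1}},\qquad Y(X)=Y(P)^{h\Sigma_d}.\]
Let $b_!$ be the transfer, which is $G$-equivariant by naturality. Its composite with $Y(X)\to Y(P)$ is $\sum_i\mathrm{ev}_i^*$. The map $Y(X)\to Y(P)$ is injective on $\pi_*\LK$ by Proposition \ref{prop:Y}(2), and the formula follows.
\end{proof}

\begin{definition}
Let $H$ act on versal families $X^-$ and $X^+$. Points $t^\pm\in(X^\pm)^{[n]}$ are \emph{$H$-linked} if there are $H$-equivariant maps of versal families
\[X^-\leftarrow X'\to X^+\]
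and an $H$-fixed point of $X'^{[n]}$ that maps to $t^-$ and $t^+$.
\end{definition}

\begin{theorem}\label{thm:cancel}
Let $G$ act on versal families $X^\pm$, and let $j\colon(X^-)^{[n]}\to(X^+)^{[n]}$ be an injective $G$-map. Suppose that each orbit in $(X^-)^{[n]}$ contains a point $t$ which is $G_t$-linked to $j(t)$, where $G_t$ is the stabilizer. Then there is a cofiber sequence in $\Sp^{BG}$
\[S^{2d\rho}\otimes Y(X^-)\xrightarrow{\ \theta\ }Y(X^+)\to M,\]
where $d>0$ and $\rho$ is the real regular representation, such that
\[\LK M\simeq\prod_{t\notin\mathrm{im}(j)}E_t\]
in $\Sp^{BG}$. In high degrees, $\pi_*M$ is torsion free and concentrated in even degrees.
\end{theorem}
\begin{proof}
Induce each of the given correspondences up to $G$ and take the disjoint union. This gives $G$-maps
\[X^-\xleftarrow{\ a\ }X'\xrightarrow{\ b\ }X^+\]
and a $G$-stable subset $Z\subset X'^{[n]}$, such that $a$ maps $Z$ bijectively to $(X^-)^{[n]}$ and $b=j\circ a$ on $Z$.

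By Proposition \ref{prop:Y}(3), there is a class $f\in\pi_{2d}Y(X')$ whose image in $\pi_*E_z$ is a unit exactly when $z\in Z$. Since $Y(X')$ is an $E_\infty$-ring with $G$-action, $f$ has a norm
\[Nf\colon S^{2d\rho}=(S^{2d})^{\otimes G}\to Y(X')^{\otimes G}\to Y(X')\]
in $\Sp^{BG}$. Its underlying class is $f'=\prod_ggf$. As $Z$ is $G$-stable, $f'_z$ is again a unit exactly when $z\in Z$. Define $\theta$ to be the composite
\[S^{2d\rho}\otimes Y(X^-)\xrightarrow{Nf\otimes a^*}Y(X')\otimes Y(X')\to Y(X')\xrightarrow{\ b_!\ }Y(X^+).\]
Its effect on $\pi_*\LK$ is
\[(\theta y)_t=\sum_{b(z)=t}(b_z^*)^{-1}\big(f'_z\cdot a_z^*y_{a(z)}\big).\]

Filter each $\pi_*E_t$ by the powers of $\m_t$. The ring isomorphisms $a_z^*$ and $b_z^*$ preserve these filtrations, and the terms with $z\notin Z$ raise filtration. Therefore the composite of $\LK\theta$ with the projection to $\prod_{t\in\mathrm{im}(j)}E_t$ is an isomorphism on associated graded homotopy groups. The filtrations are complete, so this composite is an equivalence. It follows that the $G$-map
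\[\prod_{t\notin\mathrm{im}(j)}E_t\to\LK Y(X^+)\to\LK M\]
is an equivalence.

We have just seen that $\LK\theta$ is split injective on homotopy groups. By Proposition \ref{prop:Y}(3), $\pi_i\theta$ is then injective mod $p$ for $i\gg0$. Its source and target are finitely generated free $\Z_p$-modules, and vanish for odd $i$. So $\pi_i\theta$ is split injective, which gives the last claim.
\end{proof}

\section{An abelian variety with an action of $G$}\label{sec:abelian}
In this section and the next, we assume $n\ge2$ and fix a finite subgroup $G\subset\Sn$. Here we construct the point at which $G$ will act on our Shimura variety.

\subsection{A global division algebra}
Write $\mu$ for the group of $|G|$-th roots of unity.

\begin{lemma}\label{lem:field}
There is a CM field $F$ of degree at least $4$, in which $p$ splits completely, such that
\begin{enumerate}
\item $F(\mu)\otimes_FF_u$ is a field for every place $u\mid p$, and
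\item $F_u[G]$ is a product of matrix algebras over fields for every place $u\nmid p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F_0$ be the decomposition field of $p$ in $\Q(\mu)$, and let $F_1$ be an imaginary quadratic field in which $p$ splits. By weak approximation and Krasner's lemma, there is a totally real field $F_2\neq\Q$ in which $p$ splits completely, and whose completions at the primes $\ell\neq p$ dividing $|G|$ all contain $\mu$. Put $F=F_0F_1F_2$. For $u\mid p$ we have
\[[F_u(\mu):F_u]=[\Q(\mu):F_0]\ge[F(\mu):F],\]
which gives (1). Part (2) holds when $F_u$ contains $\mu$, by Brauer's splitting theorem. At the remaining places $|G|$ is a unit, so the group ring over the valuation ring is separable, and (2) holds there too.
\end{proof}

Fix such an $F$, and a set $\Sigma$ containing one place from each conjugate pair $\{u,\bar u\}$ above $p$. Fix $w\in\Sigma$, and put $\Sigma'=\Sigma\setminus\{w\}$. The set $\Sigma'$ is nonempty. We regard $F\subset F_w=\Q_p$ as a subfield of $D$.

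For $H\subset G$, let $Q_H$ be the $F$-span of $H$ in $D$. It is a division algebra and a simple factor of $F[H]$, so its center $Z_H$ embeds in $F(\mu)$ over $F$. The involution of $F[H]$ that conjugates $F$ and inverts $H$ is positive. It therefore preserves each simple factor, and it induces complex conjugation on the CM field $Z_H$.

For the maximal finite subgroups at odd primes, explicit algebras like the following were constructed by Behrens and Hopkins \cite{BH}.

\begin{proposition}\label{prop:global}
There is a central division algebra $\D$ of degree $n$ over $F$, with an isomorphism $\D\otimes_FF_w\cong D$, such that $\D$ contains $G$. It is split away from $p$, and $\inv_{\bar u}\D=-\inv_u\D$ for all $u\mid p$.
\end{proposition}
\begin{proof}
Write $Q=Q_G$, let $a=[Z_G:F]$, and let $b$ be the degree of $Q$ over $Z_G$. By Lemma \ref{lem:field}(1), each $u\mid p$ has a unique extension to $Z_G$, of local degree $a$, which we also call $u$. In particular $Q\otimes_FF_w$ is simple, so it embeds in $D$. It contains a field of degree $ab$, and hence $n=abc$ for an integer $c$.

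Put $i_w=\inv D$. For $u\in\Sigma'$, choose $i_u\in\frac1{ab}\Z/\Z$ with $ai_u=\inv_uQ$. Put $i_{\bar u}=-i_u$ for $u\in\Sigma$, and $i_u=0$ for $u\nmid p$. These invariants sum to zero and the least common multiple of their orders is $n$. They define a central division algebra $\D$ of degree $n$.

An embedding $Q\to\D$ exists if and only if $Q\otimes_F\D^{\mathrm{op}}$ has a module of dimension $n^2$ over $F$. This algebra has degree $bn$ over $Z_G$, so the condition says that its index divides $c$. The same criterion holds over $F_w$. Since $Q\otimes_FF_w$ embeds in $D$, the local index at $w$ divides $c$. The local index is one at $u\in\Sigma'$ by construction, and away from $p$ by Lemma \ref{lem:field}(2). The involution of $Q$ gives $\inv_{\bar u}Q=-\inv_uQ$, so the local indices at $u$ and $\bar u$ agree. The index is the least common multiple of the local indices, and so $Q$ embeds in $\D$.

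By the Skolem--Noether theorem, an isomorphism $\D\otimes_FF_w\cong D$ can be chosen to be the identity on $Q\otimes_FF_w$.
\end{proof}

\subsection{The base point}
We use Honda--Tate theory \cite{Tate2}. A Weil $q$-number $\pi$ generating a CM field determines a simple abelian variety over $\F_q$. Its endomorphism algebra is central over $\Q(\pi)$ and split away from $p$. At $u\mid p$ the invariant is $[\Q(\pi)_u:\Q_p]\,v_u(\pi)/v_u(q)$, and the $u$-part of the $p$-divisible group has slope $v_u(\pi)/v_u(q)$. Twice the dimension is $[\Q(\pi):\Q]$ times the degree of this algebra.

\begin{lemma}\label{lem:weil}
For some $k=\F_q$ with $q=p^{nr}$, there is an abelian variety $A^\circ$ over $k$ with the following properties.
\begin{enumerate}
\item $\End^0(A^\circ)=\End^0(A^\circ_{\bar k})$ is a central division algebra $\D_0$ of degree $n$ over $F$, split away from $w$ and $\bar w$, with $\D_0\otimes_FF_w\cong D$.
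\item Up to isogeny, $A^\circ[w^\infty]$ is a one-dimensional formal group of height $n$, and $A^\circ[u^\infty]$ is \'etale for $u\in\Sigma'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The ideal $\mathfrak a=w\,\bar w^{n-1}\prod_{u\in\Sigma'}\bar u^n$ satisfies $\mathfrak a\bar{\mathfrak a}=(p^n)$. Choose $h>0$ with $\mathfrak a^h=(a)$, and write $a\bar a=p^{nh}\epsilon_0$, where $\epsilon_0$ is a real unit. Put $r=2h$ and $\pi=a^2/\epsilon_0$. Then $\pi\bar\pi=q$. The slopes of $\pi$ at $w,\bar w,u,\bar u$ are $1/n,(n-1)/n,0,1$, for $u\in\Sigma'$.

We check that $F'=\Q(\pi^j)$ equals $F$ for every $j\ge1$. As $p$ splits completely, exactly $[F:F']$ places of $F$ have the same restriction to $F'$ as $w$, and they all have slope $1/n$. If $n>2$, this forces $F'=F$. If $n=2$ and $F'\ne F$, then $F/F'$ is quadratic and its nontrivial automorphism exchanges $w$ and $\bar w$. Automorphisms of $F$ act freely on the places above $p$, so this one is complex conjugation. But $\pi^j$ is not real, because its slopes at $u$ and $\bar u$ differ for $u\in\Sigma'$.

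Let $A^\circ$ correspond to $\pi$. All the claims follow from Honda--Tate theory. The map $\D_0\otimes_FF_w\to\End^0(A^\circ_{\bar k}[w^\infty])\cong D$ is an isomorphism because both algebras are simple of dimension $n^2$.
\end{proof}

Let $B$ be the central division algebra over $F$ with Brauer class $[\D_0]-[\D]$, and let $\beta$ be its degree. It is split at $w$ and away from $p$, and $\inv_{\bar u}B=-\inv_uB$. By Albert's classification \cite[Section 21]{Mum}, these conditions give a positive involution $*$ of $B$ extending complex conjugation.

Choose maximal orders $\cO_{B,u}$ for $u\in\Sigma$, and put $\cO_{B,\bar u}=\cO_{B,u}^*$. They determine a $*$-stable maximal $\Z_{(p)}$-order $\cO_B\subset B$. Fix a rank one idempotent $\epsilon\in\cO_{B,w}\cong M_\beta(\Z_p)$.

\begin{definition}\label{def:triple}
A \emph{triple} over a scheme on which $p$ is locally nilpotent consists of an abelian scheme $A'$, a ring map $\cO_B\to\End(A')\otimes\Z_{(p)}$, and a prime-to-$p$ $\Q$-polarization whose Rosati involution induces $*$. We require that $A'[u^\infty]$ be \'etale for $u\in\Sigma'$, and that $\epsilon A'[w^\infty]$ have height $n$ and dimension one.
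\end{definition}

We denote a triple by its abelian scheme. The polarization identifies $A'[\bar u^\infty]$ with the dual of $A'[u^\infty]$. Given $u\in\Sigma$ and a quasi-isogeny of $p$-divisible $\cO_{B,u}$-modules out of $A'[u^\infty]$, we may apply it at $u$ and its inverse dual at $\bar u$. The result is a new triple, the \emph{modification} of $A'$ at $u$, with a $B$-linear quasi-isogeny from $A'$ that preserves the polarization.

\begin{proposition}\label{prop:basepoint}
There is a triple $A$ over $k$, with polarization $\lambda$ and Frobenius endomorphism $\pi\in F$, such that
\[\End^0_B(A)=\End^0_B(A_{\bar k})=\D.\]
The Rosati involution $\dagger$ satisfies $g^\dagger g=1$ for all $g\in G$.
\end{proposition}
\begin{proof}
The endomorphism algebra of $(A^\circ)^\beta$ is $M_\beta(\D_0)\cong B\otimes_F\D$, and the centralizer of $B$ in it is $\D$. An abelian variety with a rational action of an algebra with positive involution has a polarization inducing that involution \cite[Lemma 9.2]{Kot}. Choose one for $(B,*)$, say $\lambda_0$, and put $\lambda=\sum_{g\in G}g^\vee\lambda_0g$. This $\Q$-polarization is $G$-invariant. It still induces $*$, because $G$ commutes with $B$.

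Pass to an isogenous variety on which $\cO_B$ acts by prime-to-$p$ quasi-endomorphisms. For $u\in\Sigma$, the polarization $\lambda$ gives a quasi-isogeny from the $\bar u$-part of the $p$-divisible group to the dual of the $u$-part. Applying these quasi-isogenies at the places $\bar u$ makes $\lambda$ prime to $p$. The conditions of Definition \ref{def:triple} follow from Lemma \ref{lem:weil}(2).
\end{proof}

\section{The Shimura varieties}\label{sec:shimura}
We now put $A$ in a versal family with $G$-action. The moduli problem is a variant of those in \cite{Kot} and \cite{HT}, for a unitary group of signature $(1,n-1)$ at one real place and $(0,n)$ at the others. We need only its $p$-adic completion. We measure level structures against $A$ itself, so that one finite field serves for all levels.

\subsection{The moduli problem}
For a triple $A'$, put
\[V(A')=V^p(A')\times\prod_{u\in\Sigma'}V_u(A').\]
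Here $V^p$ is the rational adelic Tate module away from $p$, and $V_u$ is the rational Tate module of the \'etale group $A'[u^\infty]$. Let $T(A')\subset V(A')$ be the integral Tate module. An \emph{isometry} is a $B$-linear isomorphism that preserves the Weil pairings on $V^p$.

Write $V=V(A)$. This is a local system on $\Spec k$, and hence on every $W(k)$-scheme on which $p$ is locally nilpotent. Let $U$ be the group of isometries of its geometric fiber. Frobenius acts through the central element $\pi$, so $U$ acts on the local system. We have inclusions
\[G\subset I:=\{c\in\D:c^\dagger c=1\}\subset U.\]

Choose a $*$-stable $\cO_F$-order $\cO\subset B$ with $\cO\otimes\Z_{(p)}=\cO_B$. Choose a compact open $\cO[G]$-submodule $\Lambda\subset V$ on which the pairing is integral. Let $\cS$ be a nonempty finite set of primes, not containing $p$, such that for $\ell\notin\cS\cup\{p\}$ the prime $\ell$ is unramified in $F$ and does not divide $2|G|$, the order $\cO_\ell=\cO\otimes\Z_\ell$ is maximal, and $\Lambda_\ell$ is self-dual. For $N\ge3$ a power of $\prod_{\ell\in\cS}\ell$, put
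\[K=\{g\in U:g\Lambda=\Lambda\text{ and $g$ acts trivially on }\Lambda/N\}.\]
This compact open subgroup is normalized by $G$.

\begin{lemma}\label{lem:local}
The following holds for $N$ large. Let $H\subset G$, and let $\sigma\colon H\to U$ be a homomorphism with $\sigma(h)\in hK$ for all $h$. Then there is an isometry of $V_\ell$ carrying the given action of $H$ to the action through $\sigma$, in each of the following cases:
\begin{enumerate}
\item $\ell\in\cS$;
\item $\ell\notin\cS\cup\{p\}$, and the two $B[H]$-module structures on $V_\ell$ are isomorphic.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), the element
\[y=\frac1{|H|}\sum_{h\in H}\sigma(h)h^{-1}\in\End_B(V_\ell)\]
satisfies $\sigma(h)y=yh$. It tends to $1$ as $N$ grows, uniformly in $\sigma$. The element $y^\dagger y$ is self-adjoint and commutes with $H$. For large $N$, the binomial series defines $(y^\dagger y)^{-1/2}$ with the same two properties. Then $y(y^\dagger y)^{-1/2}$ is the required isometry.

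In case (2), both actions preserve the self-dual lattice $\Lambda_\ell$. The ring $\cO_\ell[H]$ is a product of matrix algebras over unramified extensions of $\Z_\ell$, so the two lattices are isomorphic as modules. The two pairings then differ by a self-adjoint unit $s$ of $\End_{\cO_\ell[H]}(\Lambda_\ell)$. This ring is again a product of matrix algebras. Its center is \'etale quadratic over the subring fixed by $\dagger$, because $\ell$ is unramified in $F$. By Lang's theorem and Hensel's lemma, $s=c^\dagger c$ for a unit $c$; this is the argument of \cite[Lemma 7.2]{Kot}.
\end{proof}

Fix such an $N$. We enlarge $k$, replacing $\pi$ by a power, so that $\pi\equiv1\bmod N$. Everything below remains valid if $k$ is enlarged further.

\begin{definition}
Let $K'$ be an open subgroup of a conjugate of $K$. For a locally Noetherian $W(k)$-scheme on which $p$ is locally nilpotent, a point of $\Sh_{K'}$ is a triple $A'$ together with a monodromy-invariant $K'$-orbit $\eta K'$ of isometries $\eta\colon V\to V(A')$. An isomorphism of such data is a $B$-linear quasi-isogeny that preserves the polarization and the orbit, and that is an isomorphism on $A'[w^\infty]$.
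\end{definition}

If $g\in U$ and $g^{-1}K'g\subset K''$, then $\eta K'\mapsto\eta gK''$ defines a \emph{Hecke map} $\Sh_{K'}\to\Sh_{K''}$. In particular $G$ acts on $\Sh:=\Sh_K$.

With $|k|=p^{nr}$, the element $p^r/\pi$ of $F_w=\Q_p$ is a unit. Let $\chi$ be the rank one $\Z_p$-local system on $\Spec k$ such that tensoring a $p$-divisible group with $\chi$ multiplies its Frobenius endomorphism by this unit. We equip $\Sh_{K'}$ with the $p$-divisible group
\[\cG=\epsilon A'[w^\infty]\otimes\chi.\]
Hecke maps do not change $A'$, so they preserve $\cG$, compatibly with composition.

\begin{proposition}\label{prop:geometry}
The functor $\Sh_{K'}$ is represented by a proper $p$-adic formal scheme over $W(k)$, and its objects have no nontrivial automorphisms. The map $\Sh_{K'}\to\cM$ is formally \'etale, and $\omega$ is ample on the special fiber.
\end{proposition}
\begin{proof}
Some Hecke map exhibits $\Sh_{K'}$ as a finite \'etale cover of $\Sh$, so we may assume $K'=K$.

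\emph{Representability.} We follow \cite[Section 5]{Kot}. By a prime-to-$p$ quasi-isogeny and modifications at $\Sigma'$, each object is isomorphic to one with $\eta(\Lambda)=T(A')$. An isomorphism between two such objects is an isomorphism of abelian schemes. For such an object, $\cO$ acts on $A'$, the $\Q$-polarization is a polarization of fixed degree prime to $p$, and $\eta K$ is determined by the level structure $\Lambda/N\cong A'[N]$.

Since $N\ge3$, polarized abelian schemes of this dimension and degree with level $N$ structure have a quasi-projective fine moduli scheme $\mathfrak A$ \cite[Chapter 7]{GIT}. Actions of $\cO$ compatible with the Rosati involution are parametrized by a finite unramified scheme over $\mathfrak A$. The remaining conditions concern the dimensions of the groups $A'[u^\infty]$ and the existence of an isometry $\Lambda\to T(A')$ lifting the level structure. They are open and closed. So $\Sh$ is finite over the $p$-adic completion of $\mathfrak A_{W(k)}$.

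\emph{Properness.} Consider a point over the fraction field of a discrete valuation ring of characteristic $p$. After a finite extension, $A'$ extends to a semi-abelian scheme with an action of $\cO_F$. Its Lie algebra splits over $\cO_F/p=\prod_{u\mid p}\F_p$. The component at a place $u\in\Sigma'$ is zero, since it is zero generically. The character group of the toric part of the special fiber is a projective $\cO_F$-module, so all components of the Lie algebra of this torus have the same rank. As $\Sigma'$ is nonempty, the torus is trivial. Thus $A'$ has good reduction. The point extends to $\mathfrak A$, and by finiteness to $\Sh$.

\emph{Formal \'etaleness.} By the Serre--Tate theorem, lifting a triple along a nilpotent thickening amounts to lifting its $p$-divisible group with the action and the polarization. This amounts to lifting the $\cO_{B,u}$-modules $A'[u^\infty]$ for $u\in\Sigma$. Those with $u\in\Sigma'$ are \'etale and lift uniquely. So do the level structure, $\chi$, and the $W(k)$-algebra structure. By Morita equivalence, lifting $A'[w^\infty]$ amounts to lifting $\cG$.

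\emph{Ampleness.} We work on the special fiber. Let $\delta_u$ be the determinant of the bundle of invariant differentials of $A'[u^\infty]$. The Hodge filtration shows that the $u$-part of $H^1_{\mathrm{dR}}(A')$ has determinant $\delta_u\otimes\delta_{\bar u}^{-1}$. The conjugate filtration shows that this line bundle is isomorphic to its own $p$-th power. Hence $[\delta_u]=[\delta_{\bar u}]$ in the rational Picard group. Now $\delta_u$ is trivial for $u\in\Sigma'$, and $\delta_w\cong\omega^\beta$. So the determinant of the Hodge bundle of $A'$ has class $2\beta[\omega]$. That determinant is ample on $\mathfrak A$ \cite[Chapter IX]{MB}, and the map to $\mathfrak A$ is finite.
\end{proof}

\subsection{The points of height $n$}
For $i\in\Z$, let $A_i$ be the modification of $A$ at $w$ given by the $i$-th power of the relative Frobenius of $A[w^\infty]$. The quasi-isogeny $\epsilon A[w^\infty]\to\epsilon A_i[w^\infty]$ has height $i$, and $V(A_i)=V$. For $g\in U$ we obtain a point
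\[[i,g]:=(A_i,gK')\in\Sh_{K'}(k)\]
at which $\cG$ is connected.

A quasi-isogeny of height zero between one-dimensional formal groups over a field is an isomorphism. It follows that $[i,g]=[i',g']$ if and only if some $c\in I$ has height $i-i'$ on $\epsilon A[w^\infty]$ and satisfies $cgK'=g'K'$. So the rule
\[\Phi[i,g]=[i+1,g]\]
defines a permutation of these points, which commutes with all Hecke maps.

Part (1) of the next proposition is a familiar property of the basic locus; compare \cite[Chapter 6]{RZ} and \cite[Chapter 14]{BL}. We need the equivariant refinement (2).

\begin{proposition}\label{prop:isogeny}\leavevmode
\begin{enumerate}
\item Every point of $\Sh_{K'}(\bar k)$ at which $\cG$ is connected has the form $[i,g]$.
\item If such a point of $\Sh$ is fixed by $H\subset G$, it has the form $[i,g]$ with
\begin{equation}\label{eq:adapted}
g^{-1}hg\in hK\quad\text{for all }h\in H.
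\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
We prove both parts together, taking $H$ trivial for (1). Let the point be $(A',\eta K')$, with polarization $\lambda'$. For $h\in H$ there is a unique automorphism $\alpha(h)$ of the triple $A'$, in the sense of the moduli problem, with $\alpha(h)\eta\in\eta hK'$. By uniqueness $\alpha$ is a homomorphism, and Lemma \ref{lem:local} applies to $\sigma=\eta^{-1}\alpha\eta$.

We first find a $B[H]$-linear quasi-isogeny $A\to A'$. Choose a model of $A'$ and its endomorphisms over the degree $j$ extension of $k$, with Frobenius $\pi'$. For each $u\mid p$, the group $A'[u^\infty]$ is isoclinic of the same slope as $A[u^\infty]$. So the element $\pi'\pi^{-j}$ of $F[\pi']$, which is a product of number fields, has absolute value one at the places above $p$. The same holds at all other places, since $\pi'$ and $\pi^j$ are Weil numbers of the same weight. By Kronecker's theorem it is a root of unity. After increasing $j$, we have $\pi'=\pi^j\in F$.

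Tate's theorem \cite{Tate1} now gives
\begin{equation}\label{eq:tate}
\Hom^0_{B[H]}(A,A')\otimes\Q_\ell=\Hom_{B[H]\otimes\Q_\ell}(V_\ell(A),V_\ell(A'))\qquad(\ell\ne p).
\end{equation}
For $\ell\in\cS$, the right side contains an isomorphism by Lemma \ref{lem:local}(1). Isomorphisms form a Zariski open set, so there is a $B[H]$-linear quasi-isogeny $\varphi\colon A\to A'$. Its existence verifies the hypothesis of Lemma \ref{lem:local}(2). Hence the right side of \eqref{eq:tate} contains an isometry for every $\ell\neq p$.

Next we arrange that $\varphi$ preserves polarizations. Let $C$ be the centralizer of $H$ in $\D$. It is a division algebra with center $Z_H$, and $\dagger$ restricts to an involution of the second kind on it. Write $\varphi^\vee\lambda'\varphi=\lambda s$, where $s\in C^\times$ is self-adjoint. We must solve
\begin{equation}\label{eq:herm}
c^\dagger sc=1
\end{equation}
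with $c\in C$. Over $\Q_\ell$ with $\ell\ne p$, a solution is obtained by writing an isometry in \eqref{eq:tate} as $\varphi c$. Over $\Q_p$, the algebra is a product of two factors exchanged by $\dagger$; if $s=(s_1,s_1^\dagger)$, we take $c=(s_1^{-1},1)$. Over $\R$, the eigenvalues of $s$ are positive because $\lambda$ and $\lambda s$ are $\Q$-polarizations, and we take $c=s^{-1/2}$.

Landherr's Hasse principle \cite[Chapter 10, Section 6]{Sch} says that hermitian forms over a division algebra with involution of the second kind over a number field are isometric if they are isometric at every place. So \eqref{eq:herm} has a solution in $C$, and we replace $\varphi$ by $\varphi c$.

Let $i$ be the height of $\varphi$ on $\epsilon A[w^\infty]$, and put $g=\varphi^{-1}\eta\in U$. Then $\varphi$ is an isomorphism from $[i,g]$ to the given point, and $g^{-1}hg=\sigma(h)\in hK$.
\end{proof}

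By Propositions \ref{prop:geometry} and \ref{prop:isogeny}(1), each $\Sh_{K'}$ is a versal family.

\subsection{The action of $G$}
We collect the properties of $\Sh$ that are used in the next section.

\begin{theorem}\label{thm:shimura}
The versal family $\Sh$ with its $G$-action has the following properties.
\begin{enumerate}
\item $Y(\Sh)$ is nilpotent.
\item The point $x=[0,1]$ is fixed by $G$. For every $G$-fixed $t\in\Sh^{[n]}$, there is a $G$-equivariant equivalence of $E_\infty$-rings $E_t\simeq E(k,\Gamma)$.
\item If $t,t'\in\Sh^{[n]}$ are fixed by $H\subset G$, there is an integer $m$ such that $\Phi^it$ and $\Phi^{i+m}t'$ are $H$-linked for all $i$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1), we check the hypothesis of Proposition \ref{prop:nilpotent}. Suppose $h\neq1$ fixes a geometric point $(A',\eta K)$ of any height. It acts on the fiber of $\cG$ through $\alpha(h)^{-1}$, where $\alpha$ is defined as in the previous proof. By Lemma \ref{lem:local}(1), the action of $\alpha(h)-1$ on $V_\ell(A')$ is conjugate to that of $h-1$ on $V_\ell$, for $\ell\in\cS$. The element $h-1$ is invertible, because $\D$ is a division algebra. So $\alpha(h)-1$ is a quasi-isogeny of $A'$, and it is nonzero on the identity component of $\epsilon A'[w^\infty]$.

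For (2), each $h\in G$ lies in $I$ and has height zero, so $[0,h]=[0,1]$. Now write $t=[i,g]$ with $g$ satisfying \eqref{eq:adapted}. Then $\alpha(h)=h$, so $G$ acts on $\cG_t=\epsilon A_i[w^\infty]\otimes\chi$ through its inclusion in $\D$. By the choice of $\chi$, the Frobenius endomorphism of $\cG_t$ over $k$ is $p^r$, as is that of $\Gamma$. An isomorphism $\cG_t\cong\Gamma$ over $\bar k$ commutes with $p^r$, and is therefore defined over $k$.

This gives an isomorphism $\D\otimes_FF_w\cong D$. By Skolem--Noether, it differs from the one in Proposition \ref{prop:global} by conjugation by an element of $D^\times$. The group $D^\times$ is generated by $\Sn$ and the Frobenius isogeny of $\Gamma$, and conjugation by the latter is the action of the Frobenius automorphism of $k$. So an automorphism of the pair $(k,\Gamma)$ intertwines the two actions of $G$.

For (3), write $t=[i_0,g]$ and $t'=[i_1,g']$, with $g$ and $g'$ satisfying \eqref{eq:adapted}. Put $m=i_0-i_1$ and
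\[K'=gKg^{-1}\cap g'Kg'^{-1}.\]
By \eqref{eq:adapted}, $H$ normalizes $K'$, so it acts on $\Sh_{K'}$. Also $hgK=ghK$ and $hg'K=g'hK$ for $h\in H$, so the Hecke maps
\[\Sh\xleftarrow{\ g\ }\Sh_{K'}\xrightarrow{\ g'\ }\Sh\]
are $H$-equivariant. The point $[i_0+i,1]$ of $\Sh_{K'}$ is fixed by $H$, and its images are $\Phi^it$ and $\Phi^{i+m}t'$.
\end{proof}

\section{The connective models}\label{sec:models}
We can now prove the theorems of the introduction. When $n=1$, Lubin--Tate space is $\Spf W(k)$, which is itself a versal family. Propositions \ref{prop:fp}, \ref{prop:Y} and \ref{prop:nilpotent} then show that both theorems hold with $\be=\br=\tau_{\ge0}E(k,\Gamma)$ and $\Delta=1$. In their proofs we assume $n\ge2$.

\subsection{The $E_\infty$ models}
\begin{theorem}\label{thm:ring}
For every sufficiently large finite field $k$, there are a connective $E_\infty$-ring $\br$ in genuine $G$-spectra, an $E_\infty$-map $\br\to E(k,\Gamma)$, and a class $\Delta\in\pi_*\br^G$ such that, for every $H\subset G$,
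\begin{enumerate}
\item $\br^H$ is an fp spectrum of type $n$,
\item $\LK\br^H\to E(k,\Gamma)^{hH}$ is the projection onto a direct factor, and
\item $\LK(\br^H[\Delta^{-1}])\to E(k,\Gamma)^{hH}$ is an equivalence.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $Y=Y(\Sh)$ and $\br=\tau_{\ge0}Y$. By Proposition \ref{prop:Y} and Theorem \ref{thm:shimura}, $Y$ is coherent and nilpotent, and there is an equivariant splitting
\[\LK Y\simeq E(k,\Gamma)\times E',\qquad E'=\prod_{t\neq x}E_t.\]
Parts (1) and (2) follow from Proposition \ref{prop:fp}.

By Proposition \ref{prop:Y}(3), there is a class $f\in\pi_*Y$ of positive even degree whose image in $\pi_*E_t$ is a unit exactly when $t=x$. The invariant class $f'=\prod_ggf$ has the same property. In the homotopy fixed point spectral sequence, everything above the zero line is killed by $|G|$. By the Leibniz rule, if a power of $f'$ survives to some page, then its $|G|$-th power survives to the next. By (N2), some power of $f'$ lifts to a class $\Delta\in\pi_*Y^{hG}$. It has positive degree, so it lies in $\pi_*\br^G$.

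The class $\Delta$ acts invertibly on $E(k,\Gamma)$, and hence on $E(k,\Gamma)^{hH}$. On the other hand, $E'[\Delta^{-1}]$ is $K(n)$-acyclic, since $\Delta\in\m_t\pi_*E_t$ for $t\ne x$. As a module over $Y$, the object $E'$ is nilpotent. By (N3),
\[E'^{hH}[\Delta^{-1}]\simeq(E'[\Delta^{-1}])_{hH},\]
and this is $K(n)$-acyclic. This proves (3).
\end{proof}

\begin{remark}
The point $x$ of the quotient stack $[\Sh/G]$ has automorphism group $G$. So the realization question of Behrens and Hopkins \cite{BH} has a positive answer for every $p$, $n$ and $G$, once the imaginary quadratic field may be replaced by a CM field and $B$ may ramify at the places of $\Sigma'$ and their conjugates.
\end{remark}

\subsection{Removing the other points}
If $k'/k$ has degree $\nu$, there is an equivalence of spectra with $G$-action
\begin{equation}\label{eq:basechange}
E(k,\Gamma)^{\oplus\nu}\simeq E(k',\Gamma).
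\end{equation}
Indeed, $G$ acts on $E(k',\Gamma)$ by maps of algebras over the spherical Witt vectors of $k'$, and a basis of $W(k')$ over $W(k)$ gives the equivalence.

\begin{theorem}\label{thm:exact}
For every sufficiently large finite field $k$, there is a connective genuine $G$-spectrum $\be$ with a map $\be\to E(k,\Gamma)$ such that, for every $H\subset G$, the spectrum $\be^H$ is fp of type $n$ and $\be^H\to E(k,\Gamma)^{hH}$ is a $K(n)$-localization. The underlying homotopy groups of $\be$ are torsion free and concentrated in even degrees.
\end{theorem}
\begin{proof}
We start with the field $k$ of Section \ref{sec:shimura} and the finite $G$-set $\cT=\Sh^{[n]}$. Since $x$ is fixed, $|\cT^H|>0$ for every $H\subset G$. Counting fixed points embeds the Burnside ring of $G$ in $\prod_{(H)}\Z$ with finite index. So, for some $\nu_0>0$, there are finite $G$-sets $\Omega^\pm$ with
\[|(\Omega^+)^H|-|(\Omega^-)^H|=\nu_0/|\cT^H|\quad\text{for all }H\subset G.\]
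A finite $G$-set is determined by its numbers of fixed points. Hence there is an injective $G$-map
\[j_0\colon\cT\times\Omega^-\to\cT\times\Omega^+\]
whose complement consists of $\nu_0$ fixed points.

Points matched by $j_0$ are linked only up to a power of $\Phi$, and we now correct for this. Let $\Phi$ act on $\cT\times\Omega^\pm$ through the first factor, and let $\nu_1$ be its order on $\cT$. Put
\[X^\pm=\Sh\times\Omega^\pm\times\Z/\nu_1,\]
with trivial action on the last factor. In each orbit of $\cT\times\Omega^-$ choose a point $t$, with stabilizer $H$. The images of $t$ and $j_0(t)$ in $\cT$ are fixed by $H$. Let $m(t)$ be the integer that Theorem \ref{thm:shimura}(3) provides for them, and extend $m$ to a function that is constant on orbits.

Every point of $(X^\pm)^{[n]}$ is uniquely of the form $(\Phi^it,i)$, with $t\in\cT\times\Omega^\pm$ and $i\in\Z/\nu_1$. Define
\[j(\Phi^it,i)=\big(\Phi^{i+m(t)}j_0(t),\,i+m(t)\big).\]
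Since $\Phi$ commutes with $G$, this is an injective $G$-map. Its complement consists of the $\nu=\nu_0\nu_1$ points $(\Phi^it,i)$ with $t\notin\mathrm{im}(j_0)$, all of which are fixed by $G$. If $t$ is one of the chosen points, then $(\Phi^it,i)$ has stabilizer $H$. This point and its image under $j$ lie on $H$-stable copies of $\Sh$ in $X^-$ and $X^+$, and they are $H$-linked by the choice of $m(t)$.

Theorem \ref{thm:cancel} now gives a cofiber sequence
\[S^{2d\rho}\otimes Y(X^-)\to Y(X^+)\to M.\]
The first two terms are coherent. They are modules over $Y(\Sh)$, hence nilpotent. So $M$ is coherent and nilpotent. By Theorem \ref{thm:shimura}(2) and \eqref{eq:basechange},
\[\LK M\simeq E(k,\Gamma)^{\oplus\nu}\simeq E(k',\Gamma)\]
in $\Sp^{BG}$, where $[k':k]=\nu$.

Choose $c\ge0$ so large that $\pi_*M$ is even and torsion free in degrees at least $c$, and put $\be=\tau_{\ge c}M$. The ring $E(k',\Gamma)^{hH}$ is nonzero, so Proposition \ref{prop:fp} proves the theorem for $k'$. For a finite extension of $k'$, take a sum of copies of $\be$ and use \eqref{eq:basechange} again.
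\end{proof}

\begin{corollary}\label{cor:extended}
For every finite subgroup $G'\subset\Gn$, a nonempty finite sum of copies of $E_n^{hG'}$ is the $K(n)$-localization of a connective fp spectrum of type $n$.
\end{corollary}
\begin{proof}
Put $G=G'\cap\Sn$ and $W=W(\F_{p^n})$. By Theorem \ref{thm:exact} and \eqref{eq:basechange}, the claim holds for $E_n^{hG}$. The group $G'/G$ acts faithfully on $W$, and semilinearly on the $W$-algebra $\pi_*E_n^{hG}$. By Galois descent its higher cohomology vanishes, and
\[\pi_*E_n^{hG}\cong W\otimes_{W^{G'/G}}\pi_*E_n^{hG'}.\]
A basis of $W$ over $W^{G'/G}$ therefore splits $E_n^{hG}$ as a sum of $|G'/G|$ copies of $E_n^{hG'}$, as in \cite[Lemma 1.37]{BG}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BHSZ} A. Beaudry, M. A. Hill, X. D. Shi and M. Zeng, \emph{Models of Lubin--Tate spectra via Real bordism theory}, Adv. Math. 392 (2021), 108020.
\bibitem{BH} M. Behrens and M. J. Hopkins, \emph{Higher real $K$-theories and topological automorphic forms}, J. Topol. 4 (2011), 39--72.
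\bibitem{BL} M. Behrens and T. Lawson, \emph{Topological automorphic forms}, Mem. Amer. Math. Soc. 204 (2010), no. 958.
\bibitem{BG} I. Bobkova and P. G. Goerss, \emph{Topological resolutions in $K(2)$-local homotopy theory at the prime $2$}, J. Topol. 11 (2018), 918--957.
\bibitem{Car} C. Carrick, \emph{On the Adams spectral sequence of $eo_2(C_4)$}, arXiv:2611.16531.
\bibitem{CH} C. Carrick and M. A. Hill, \emph{On higher real $K$-theories and finite spectra}, arXiv:2507.07051.
\bibitem{CHR} C. Carrick, M. A. Hill and D. C. Ravenel, \emph{The homological slice spectral sequence in motivic and Real bordism}, arXiv:2304.01960.
\bibitem{Dav} J. M. Davies, \emph{On Lurie's theorem and applications}, arXiv:2007.00482.
\bibitem{DH} E. S. Devinatz and M. J. Hopkins, \emph{Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology 43 (2004), 1--47.
\bibitem{GH} P. G. Goerss and M. J. Hopkins, \emph{Moduli spaces of commutative ring spectra}, in Structured ring spectra, London Math. Soc. Lecture Note Ser. 315, 2004, 151--200.
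\bibitem{HT} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151, Princeton University Press, 2001.
\bibitem{Hew} T. Hewett, \emph{Finite subgroups of division algebras over local fields}, J. Algebra 173 (1995), 518--548.
\bibitem{HHR} M. A. Hill, M. J. Hopkins and D. C. Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. 184 (2016), 1--262.
\bibitem{Kot} R. E. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992), 373--444.
\bibitem{Lur} J. Lurie, \emph{Elliptic cohomology II: Orientations}, preprint, 2018.
\bibitem{MR} M. Mahowald and C. Rezk, \emph{Brown--Comenetz duality and the Adams spectral sequence}, Amer. J. Math. 121 (1999), 1153--1177.
\bibitem{MM} A. Mathew and L. Meier, \emph{Affineness and chromatic homotopy theory}, J. Topol. 8 (2015), 476--528.
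\bibitem{MNN} A. Mathew, N. Naumann and J. Noel, \emph{Nilpotence and descent in equivariant stable homotopy theory}, Adv. Math. 305 (2017), 994--1084.
\bibitem{MB} L. Moret-Bailly, \emph{Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque 129, 1985.
\bibitem{Mum} D. Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.
\bibitem{GIT} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.
\bibitem{QZ} R. Quinn and Q. Zhu, \emph{Structured quotients in Real homotopy theory}, arXiv:2606.25898.
\bibitem{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton University Press, 1996.
\bibitem{Rav} D. C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Stud. 128, Princeton University Press, 1992.
\bibitem{Sch} W. Scharlau, \emph{Quadratic and Hermitian forms}, Grundlehren Math. Wiss. 270, Springer, 1985.
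\bibitem{Tate1} J. Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. 2 (1966), 134--144.
\bibitem{Tate2} J. Tate, \emph{Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un corps fini (d'apr\`es T. Honda)}, S\'eminaire Bourbaki 1968/69, Exp. 352.
\end{thebibliography}

\end{document}
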